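# On the degrees of iterates of polynomial maps without a spectral gap

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Favre and Jonsson proved in [FJ11] that the degrees of the iterates of a polynomial map of the plane satisfy a linear recurrence. We prove the same statement for every polynomial automorphism of $\mathbf A^3$ whose degrees grow exponentially, and we show that it fails for $\mathbf A^4$. The positive result is a case of a theorem valid in all dimensions. As in [FJ07] and in Abboud's memoir [Abb23], we iterate valuations at infinity and describe the dynamics near an eigenvaluation. The main point is that we do not assume the spectral gap $\lambda_1^2>\lambda_2$, on which the constructions of eigenvaluations in [DF21], [Abb23] and [AX26] rest.

### 1.1. Dynamical degrees

Let $f$ be a dominant polynomial endomorphism of $\mathbf A^d$, $d\ge 2$, over a field of characteristic zero. Let $H$ be the hyperplane class of $\mathbf P^d$. Set
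$$\deg_p(f^n)=\big((f^n)^*H\big)^p\cdot H^{d-p},\qquad \lambda_p=\lim_n\deg_p(f^n)^{1/n},$$
the product being computed on a resolution of $f^n$. Both quantities are $0$ for $p>d$. The number $\deg_1(f^n)=\deg f^n$ is the usual degree, and the sequence $(\lambda_p)$ is log-concave. In particular $\lambda_2\le\lambda_1^2$, and $f$ is called *resonant* when equality holds.

### 1.2. Linear recurrences for polynomial maps

Bellon and Viallet [BV99] conjectured that degree sequences satisfy linear recurrences. For rational maps this is false [HP07], and $\lambda_1$ can even be transcendental [BDJ20]. For polynomial maps of the plane it is true, by [FM89] for automorphisms and by [FJ11] in general.

In higher dimension, special families have been computed; see [BvS22] and its references. The general results give asymptotics rather than exact formulas. If $f$ is not resonant, then $\deg f^n\sim C\lambda_1^n$ and $\lambda_1$ is algebraic [DF21, AX26]. In all cases $\deg f^n/\lambda_1^n$ grows at most polynomially [Hu26].

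**Theorem A.** *Let $f$ be a dominant polynomial endomorphism of $\mathbf A^d$ over a field of characteristic zero, with*
$$\lambda_1>\max(1,\lambda_3).\tag{H}$$
*Then the sequence $(\deg f^n)$ satisfies a linear recurrence with integer coefficients. So does $(\deg(P\circ f^n))$, for every nonzero polynomial $P$.*

*More precisely, each of these sequences satisfies for large $n$ a recurrence with characteristic polynomial $\chi(X^2)(X^q-b)$. Here $\chi\in\mathbf Z[X]$ is the minimal polynomial of $\lambda_1^2$, and $q,b$ are positive integers.*

### 1.3. Convergence to an eigenvaluation

We work with *degree functions*, that is, opposites of real valuations. The usual degree $\deg$ is one of them, and $f$ acts by $f_*u(P)=u(P\circ f)$. Convergence is understood pointwise.

**Theorem B.** *Assume (H). Then one of the following holds.*

1. *The sequence $\lambda_1^{-2n}f_*^{2n}\deg$ converges to a nonzero degree function $v$ with $f_*^2v=\lambda_1^2v$.*
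2. *The map $f$ is resonant, $\lambda_1$ is an integer, and $(n\lambda_1^n)^{-1}f_*^n\deg$ converges to a nonzero degree function $v$ with $f_*v=\lambda_1v$.*

The second case occurs for $(x^2,xy^2)$.

For resonant maps of the plane, Favre and Jonsson work in the valuative tree and find an invariant segment in it; see also [GR14] for germs. In higher dimension there is no tree to start from, so we extract one from the dynamics. When $\deg f^n=O(\lambda_1^n)$, a loop of recurrent valuations would bound a disc of zero area, because $\lambda_3<\lambda_1^3$. Hence there is no such loop. A local analysis then excludes branch points.

### 1.4. Discussion on the assumptions

For $d\ge3$, hypothesis (H) reads $\lambda_3<\lambda_1$. This condition was used for Zariski dense orbits by Matsuzawa and Xie [MX25]. It cannot be dropped: §9 gives a counterexample on $\mathbf A^3$ with $\lambda_3=2\lambda_1$.

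The affine space cannot be replaced by an arbitrary affine variety, because monomial maps of $\mathbb G_m^2$ can rotate a circle of valuations by an irrational angle. We do not treat the case $\lambda_1=1$, and we do not construct algebraically stable compactifications.

### 1.5. The case of automorphisms

**Theorem C.** *In characteristic zero, the degree sequence of every polynomial automorphism of $\mathbf A^3$ with $\lambda_1>1$ satisfies a linear recurrence. For every $d\ge4$, there is a polynomial automorphism of $\mathbf A^d_{\mathbf Q}$ with $\lambda_1=2$ whose degree sequence satisfies none.*

No tameness is assumed. Resonance is common in this setting: if $f$ is conjugate to a regular automorphism of $\mathbf C^3$ in the sense of [Sib99], then $f$ or $f^{-1}$ is resonant.

### Plan of the paper

Part 1 collects the tools. In Part 2, §§4–5 describe the dynamics near an eigenvaluation. Theorem B is proved in §6 when $\deg f^n/\lambda_1^n$ is unbounded, and in §7 when it is bounded. Theorems A and C are completed in §§8–9.

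# Part 1. Valuations and algebraic geometry

Degrees do not change under field extension, and each sequence under consideration involves finitely many coefficients. We therefore assume that the ground field $k$ is countable and algebraically closed. We write
$$A=k[x_1,\dots,x_d],\quad K=\operatorname{Frac}A,\quad \sigma\varphi=\varphi\circ f,$$
$$\lambda=\lambda_1,\quad D_n=\deg f^n,\quad c_n=D_n/\lambda^n .$$
Then $c_n\ge1$, $c_{n+m}\le c_nc_m$ and $c_n=e^{o(n)}$. The letter $C$ denotes varying positive constants.

## 2. Results from algebraic geometry

We consider divisor classes on birational models of $\mathbf P^d$, identified with their pullbacks to higher models. Write $\alpha\le\beta$ if $\beta-\alpha$ is pseudoeffective, and set $\alpha_n=(f^n)^*\alpha$. We have $H_n\le D_nH$. We also have $H\le CH_1$, since $H_1$ is big.

For $\varphi\in K$, let $\operatorname{ht}\varphi$ be the larger of the degrees of its numerator and denominator. The pullback $\alpha^\varphi$ of a point of $\mathbf P^1$ by $\varphi$ is nef, and $\alpha^\varphi\le(\operatorname{ht}\varphi)H$.

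**Lemma 2.1.** *If $\sigma^n\varphi_1,\dots,\sigma^n\varphi_p,\varphi_{p+1},\dots,\varphi_d$ are algebraically independent, then the degree of $K$ over the field they generate is at most $\deg_p(f^n)\prod_i\operatorname{ht}\varphi_i$.*

*Proof.* This degree is the intersection number of the $d$ corresponding nef classes. ∎

We will use the following Ptolemy inequality. We learned its proof, and its use for degree growth, from [Hu26], which builds on work of Hu and Jiang.

**Lemma 2.2.** *Fix $d-2$ nef classes, and let $(ab)$ denote the intersection of $a$ and $b$ with them. For nef classes $a,b,c,e$,*
$$\Big|\sqrt{(ab)(ce)}-\sqrt{(ae)(bc)}\Big|\le\sqrt{(ac)(be)} .$$

*Proof.* By the Hodge index theorem, the Gram matrix has at most one positive eigenvalue. This remains true when its diagonal is replaced by zeros. The new matrix has trace zero, so its determinant is at most $0$. If $x,z,y$ are the three square roots in the statement, in that order, this determinant is $(y^2-(x+z)^2)(y^2-(x-z)^2)$. ∎

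**Theorem 2.3** ([DF21, Theorem 1]). *If $\lambda_1^2>\lambda_2$, then $(c_n)$ is bounded.*

**Theorem 2.4** ([Laz04, 9.4.26 and 9.5.20]). *Let $D$ be an effective $\mathbf Q$-divisor of integral degree $m$ on $\mathbf P^d$, and let $\mathcal J(D)$ be its multiplier ideal. Then $\mathcal J(D)\otimes\mathcal O(m)$ is globally generated, and $\mathcal J(qD)\subset\mathcal J(D)^q$ for all integers $q\ge1$.*

## 3. Valuations

### 3.1. Degree functions and initial forms

A *degree function* is a homomorphism $u:K^*\to\mathbf R$, trivial on $k^*$, such that $u(\varphi+\psi)\le\max(u(\varphi),u(\psi))$. We set $u(0)=-\infty$. The center of $u$ on a projective model is that of the valuation $-u$. The topology of pointwise convergence is metrizable, since $K$ is countable.

Inequalities such as $u\le v+\varepsilon\deg$ are meant on $A$. Set $\|u\|=\max(0,u(x_1),\dots,u(x_d))$, so that $u\le\|u\|\deg$.

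Let $\operatorname{in}_u\varphi$ be the initial form of $\varphi$ in the graded domain $\bigoplus_{a}\{u\le a\}/\{u<a\}$, and let $K_u$ be the fraction field of this domain. Its transcendence degree is the sum of the rational rank of $u$ and the transcendence degree of the residue field.

If $\varphi_1,\dots,\varphi_d$ have algebraically independent initial forms, the fundamental inequality of valuation theory gives
$$[K_u:k(\operatorname{in}_u\varphi_1,\dots,\operatorname{in}_u\varphi_d)]\le[K:k(\varphi_1,\dots,\varphi_d)].\tag{1}$$

Given $v$, choose $Q_1,\dots,Q_s\in A$ whose initial forms are a transcendence basis of $K_v$, and put $L=k(Q_1,\dots,Q_s)$. Then $u|_L=v|_L$ if and only if $u(Q_i)=v(Q_i)$ for all $i$ and the $\operatorname{in}_uQ_i$ are algebraically independent.

**Lemma 3.1.** *Let $S\subset A\setminus\{0\}$ be a finite set containing the $Q_i$. There are a finite set $\mathcal R\subset A\setminus\{0\}$ and $\eta>0$ with the following property. If $u|_L=v|_L$ and $u\le v+\eta$ on $\mathcal R$, then $u=v$ on $S$, and $\operatorname{in}_vP\mapsto\operatorname{in}_uP$ defines an embedding $k(\operatorname{in}_vS)\to K_u$.*

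*In particular, $u\le v$ and $u|_L=v|_L$ imply $u=v$.*

*Proof.* Let $P\in S$. A homogeneous algebraic relation for $\operatorname{in}_vP$ gives a polynomial $R=\sum_{j=0}^ea_jP^j$ with $a_j\in k[Q]$ and $a_0a_e\neq0$. All its nonzero terms have the same value $b$ under $v$, while $v(R)<b$. If $u(R)<b$, then $u(P)=v(P)$, since otherwise the first or the last term would dominate.

Next take finitely many homogeneous generators of the ideal of relations between the $\operatorname{in}_vP$, and impose the analogous strict inequalities on their lifts. We obtain a homomorphism $k[\operatorname{in}_vS]\to K_u$. It is injective on $k[\operatorname{in}_vQ]$, and its source is a domain algebraic over that ring. So it is injective. ∎

### 3.2. A uniform upper bound

Let $N(u)\in[0,\infty]$ be the least number such that $u(x_i)\le N(u)$ and $u(\partial_i\varphi)\le u(\varphi)+N(u)$ for all $i$ and all $\varphi\in K$. Set $\mathcal V=\{N<\infty\}$. Differentiating a nonzero polynomial down to a nonzero constant gives
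$$|u(P)|\le N(u)\deg P.\tag{2}$$
Hence the sets $\{N\le C\}$ are compact.

The chain rule expresses $\sigma(\partial_i\varphi)$ in terms of the $\partial_j(\sigma\varphi)$ and the entries of $(Df)^{-1}$. By (2), the values of $f_*^ju$ on these entries are at most $CN(u)D_j$. By induction,
$$N(f_*^nu)\le C\,N(u)\,(D_0+\dots+D_n).\tag{3}$$

The next result is a form of Demailly's approximation; compare [BFJ08] and [JM12].

**Proposition 3.2.** *Let $v\in\mathcal V$, $m\ge1$ and $b\ge0$. If a degree function $u$ satisfies $u\le v+b$ on the polynomials of degree at most $m$, then*
$$u\le v+\frac{b+(2d+1)N(v)}m\,\deg .$$

*Proof.* Let $P$ have degree $q\ge1$, and let $D$ be its divisor of zeros in $\mathbf P^d$. The sections of $\mathcal J(\frac mqD)\otimes\mathcal O(m)$ form a space $V$ of polynomials of degree at most $m$. Since $\mathcal J(mD)=\mathcal O(-mD)$, Theorem 2.4 gives
$$m\,u(P)\le q\max_{R\in V}u(R).$$

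Take a log resolution of $D$ and a closed point in the closure of the center of $v$ on it. Choose local coordinates $y_j$ adapted to the exceptional divisors and to $D$. Write $dx_1\wedge\dots\wedge dx_d=J\bigwedge_j dy_j/y_j$. Then $1/J=\det(\partial_iy_j/y_j)$, so $v(1/J)\le dN(v)$.

Pick $x\in\{1,x_1,\dots,x_d\}$ with $v(x)=\|v\|$. The order of $J/x^{d+1}$ along $\{y_j=0\}$ is the log discrepancy of that divisor. By the definition of the multiplier ideal, $R^q(J/x^{d+1})^qP^{-m}$ is therefore regular at our point for every $R\in V$. Hence
$$q\,v(R)\le m\,v(P)+q(2d+1)N(v).$$
Combining the two inequalities with $u(R)\le v(R)+b$ proves the proposition. ∎

The space of polynomials of degree at most $m$ has a basis $(R_i)$ *adapted* to $v$, meaning that $v(\sum a_iR_i)=\max\{v(R_i):a_i\ne0\}$. This gives the following.

**Corollary 3.3.** *For $v\in\mathcal V$ and $\varepsilon>0$, there is a finite set $\mathcal B\subset A\setminus\{0\}$ such that $u\le v+1$ on $\mathcal B$ implies $u\le v+\varepsilon\deg$.*

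### 3.3. Skeleta

By Hironaka's theorem and the countability of $K$, there is a tower of simple normal crossing pairs $(X_i,\partial X_i)$, starting from $\mathbf P^d$ and its hyperplane at infinity, with two properties.

- Each step blows up a smooth irreducible center having normal crossings with the boundary, and adds its preimage to the boundary. The center may be a hypersurface.
- The divisor of any given $\varphi\in K^*$ is supported on $\partial X_i$ for large $i$.

Let $\Delta_i$ be the cone complex of degree functions that are monomial along the strata of $\partial X_i$. It lies in $\mathcal V$, since logarithmic derivations do not increase a monomial degree function. Let $p_i$ be the usual continuous retraction onto $\Delta_i$; see [JM12, §4]. It has the following properties.

- We have $p_0(u)=\|u\|\deg$, $\ p_ip_{i+1}=p_i$ and $u\le p_{i+1}(u)\le p_i(u)$.
- We have $p_i(u)(\varphi)=u(\varphi)$ when the divisor of $\varphi$ is supported on $\partial X_i$.
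- The center of $p_i(u)$ is the generic point of the smallest stratum containing the center of $u$.
- The point $p_i(u)$ is determined by the values of $u$ on the ideals of the strata. Hence it is determined by the values of $u$ on a finite set of polynomials depending only on $i$.

The complex $\Delta_{i+1}$ deformation retracts onto $\Delta_i$ (compare [KS06]). Indeed, a point of $\Delta_{i+1}\setminus\Delta_i$ is monomial in local coordinates of $X_i$ adapted to the boundary and to the center of the blow-up. The equations of the center that do not define boundary components have a common weight, and we let this weight decrease linearly to $0$. Along such a trajectory, the degree function increases, $p_i$ is constant, and the center on $X_i$ can only become more generic.

**Lemma 3.4.** *Fix $i$ and a finite set $S\subset A\setminus\{0\}$. On each cone of $\Delta_i$, the map $w\mapsto(w(\sigma^nP))_{P\in S}$ is continuous and piecewise linear in the weights. The $p\times p$ minors of its linear pieces are $O(\deg_p f^n)$.*

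*Proof.* Piecewise linearity is the usual description by Newton polyhedra. Let $y_1,\dots,y_l$ define the stratum, and let $y_{l+1},\dots,y_d$ restrict to a transcendence basis on it.

For $\mathbf Q$-independent weights, the $w(y_j)$ with $j\le l$ form a basis of the value group. The rows of the linear piece are, up to sign, the coordinates of the $w(\sigma^nP)$ in this basis. Consider a nonzero minor with rows $P_1,\dots,P_p$ and set of columns $I$. Its absolute value is the index of the value group of the subfield generated by $\sigma^nP_1,\dots,\sigma^nP_p$ and the $y_j$ with $j\notin I$. This index is at most the degree of $K$ over the subfield, so Lemma 2.1 applies. ∎

# Part 2. Eigenvaluations and dynamics at infinity

From now on we assume (H). By log-concavity, $\lambda_p<\lambda$ for all $p\ge3$. Set $T=\lambda^{-1}f_*$ and $v_n=f_*^n\deg$, so that $\|v_n\|=D_n$. An *eigenvaluation* is an element $v\in\mathcal V$ with $\|v\|>0$ and $Tv=v$. We will often use the implication
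$$u\le u'+\varepsilon\deg\quad\Longrightarrow\quad T^nu\le T^nu'+\varepsilon c_n\deg.\tag{4}$$

## 4. Finite generation at an eigenvaluation

Let $v$ be an eigenvaluation. Then $\sigma$ induces an endomorphism of $K_v$ that multiplies degrees by $\lambda$. We show that $K_v$ is exhausted by finitely generated invariant subfields.

Choose $Q_1,\dots,Q_s$ and $L$ as in §3.1, with $Q_1$ a coordinate such that $v(Q_1)>0$. Let $S\subset A\setminus\{0\}$ be any finite set containing the $Q_i$. Put
$$M_n=k(\operatorname{in}_v\sigma^jP: P\in S,\ j\le n),\qquad M=\bigcup_nM_n .$$
The degrees $[M_{n+1}:M_n]$ are finite. They are nonincreasing, because $M_{n+1}=M_n\cdot\sigma M_n$ and $\sigma M_{n-1}\subset M_n$. Adding finitely many iterates of its elements to $S$ does not change $M$. After doing so, we may assume that all these degrees equal one integer $a$. Then
$$M_{j+1}=M_j\otimes_{\sigma^jM_0}\sigma^jM_1.\tag{5}$$

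**Lemma 4.1.** *There is $\varepsilon_0>0$ with the following property. Suppose that $w|_L=v|_L$ and $w\le v+\varepsilon\deg$, where $\varepsilon c_j\le\varepsilon_0$ for all $j\le n$. Then $\operatorname{in}_v\sigma^jP\mapsto\operatorname{in}_w\sigma^jP$ defines a degree-preserving embedding $M_n\to K_w$.*

*Proof.* Apply Lemma 3.1 to $S\cup\sigma S$. By (4), if $\varepsilon_0$ is small, then $T^jw\le v+\eta$ on $\mathcal R$ for all $j\le n$.

Suppose that $T^jw=v$ on $L$. Lemma 3.1 shows that the $\sigma Q_i$ have the same values for $T^jw$ as for $v$, and algebraically independent initial forms. So $T^{j+1}w=v$ on $L$. By induction we obtain embeddings $\sigma^jM_1\to K_w$ for $j\le n$, and they glue by (5). ∎

A homogeneous element of $M_0$ has the form $G(\operatorname{in}_vS)/G'(\operatorname{in}_vS)$, where $G,G'$ are homogeneous for the weights $v(P)$. By a *lift* of it we always mean such a quotient $G(S)/G'(S)\in K$.

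**Proposition 4.2.** *We have $M=M_0$. Moreover, let $\varphi_1,\dots,\varphi_s\in M$ be homogeneous. Whenever the left side below is finite,*
$$[M:k(\sigma^n\varphi_1,\dots,\sigma^n\varphi_p,\varphi_{p+1},\dots,\varphi_s)]\le e^{o(n)}\deg_p(f^n).\tag{6}$$

*Proof.* We first construct, for each $m\ge1$, an approximation $w$ of $v$ whose complexity is polynomial in $m$.

Let $(R_i)$ be an adapted basis of the polynomials of degree at most $m$. Put $y_i=R_i/Q_1^{a_i}$ with $a_i=\lceil v(R_i)/v(Q_1)\rceil$. Then $v(y_i)\le0$, and $\operatorname{ht}y_i=O(m)$ by (2).

Let $\mathcal O$ be the valuation ring of $v|_L$. The domain $\mathcal O[(y_i)]$ has fraction field $K$. Its special fiber is nonempty, because the domain lies in the valuation ring of $v$. For a domain of finite type over a valuation ring, every component of the special fiber has the dimension of the generic fiber [Sta, Tag 00QK]. Here this dimension is $d-s$.

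Choose a valuation ring of $K$ dominating the local ring at the generic point of such a component. By Abhyankar's inequality, its value group is torsion over that of $L$. So it defines a degree function $w$ with $w|_L=v|_L$ and $w(y_i)\le0$. After renumbering, $Q_1,\dots,Q_s,y_1,\dots,y_{d-s}$ have algebraically independent initial forms for $w$.

We have $w(R_i)\le v(R_i)+v(Q_1)$, so $w\le v+(C/m)\deg$ by Proposition 3.2. Given $n$, Lemma 4.1 therefore applies for some $m=e^{o(n)}$. The elements $\operatorname{in}_wy_1,\dots,\operatorname{in}_wy_{d-s}$ are algebraically independent over the image of $M_n$. By (1) and Lemma 2.1,
$$a^n\le[M_n:k(\operatorname{in}_vQ)]\le[K:k(Q,y_1,\dots,y_{d-s})]\le Cm^d=e^{o(n)}.$$
Hence $a=1$ and $M=M_0$.

Now let $\tilde\varphi_i$ be lifts of the $\varphi_i$. The same estimate, with $\sigma^n\tilde\varphi_1,\dots,\sigma^n\tilde\varphi_p,\tilde\varphi_{p+1},\dots,\tilde\varphi_s$ in place of $Q$, gives (6). ∎

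Let $\kappa$ be the field of elements of degree $0$ in $M$, and let $t$ be its transcendence degree. Choose homogeneous elements $\bar g_1,\dots,\bar g_r\in M$ whose degrees form a basis of the group $\Lambda\subset\mathbf R$ generated by $v(S)$. Then $M=\kappa(\bar g_1,\dots,\bar g_r)$ and $s=r+t$. The numbers $r$ and $t$ are the rational rank and the residual transcendence degree of $v$.

We have $\sigma\bar g_i\in\kappa^*\prod_j\bar g_j^{B_{ij}}$, where $B$ is the integer matrix of multiplication by $\lambda$ on $\Lambda$. The minimal polynomial of $B$ is that of $\lambda$, so $B$ is diagonalizable. Let $E\subset\mathbf R^r$ be the invariant subspace corresponding to the eigenvalues of modulus $\lambda$. Put $e=[\kappa:\sigma\kappa]$.

**Corollary 4.3.** *We have $t\le1$, and the spectral radius of $B$ is $\lambda$. Moreover $\dim E\le2$ and $(B/\lambda)^2=\mathrm{id}$ on $E$. If $t=1$, then $\dim E=1$ and $e\le\lambda$.*

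*Proof.* Order the eigenvalues $\beta_i$ of $B$ by decreasing modulus; one of them is $\lambda$. Consider a nonzero $q\times q$ minor of $B^n$. Apply $\sigma^n$ to a transcendence basis of $\kappa$ and to the $\bar g_i$ indexed by the rows of the minor. Adjoin the $\bar g_j$ not indexed by its columns. The degree of $M$ over the resulting field is at least $e^n$ times the absolute value of the minor. So (6) gives
$$e\,|\beta_1\cdots\beta_q|\le\lambda_{t+q}\qquad(1\le q\le r).$$

For $q=1$ we get $\lambda\le\lambda_{t+1}$, hence $t\le1$.

If $t=1$, the case $q=2$ shows that, apart from one copy of $\lambda$, all eigenvalues have modulus less than $1$. The case $q=1$ gives $e\lambda\le\lambda_2\le\lambda^2$.

If $t=0$, the cases $q=1$ and $q=3$ show that $|\beta_1|=\lambda$ and that at most two eigenvalues have this modulus. A second one is then necessarily real. ∎

## 5. Local normal forms

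We keep the notation of §4. We show that near $v$, the values on $S$ are linear functions of finitely many parameters, and that these parameters evolve linearly.

### 5.1. Coordinates near an eigenvaluation

Let $W$ be the smooth projective model of $\kappa$, and let $h:W\to W$ be the morphism induced by $\sigma$. If $t=0$, then $W$ is a single point, which we call generic.

If $t=1$, let $e_\xi\le\lambda$ be the ramification index of $h$ at a closed point $\xi$. Call a cycle of $h$, and its points, *exceptional* if $e_\xi=\lambda$ all along the cycle. Exceptional points are totally ramified, so there are at most two of them by the Riemann–Hurwitz formula.

Let $g_i$ be lifts of the $\bar g_i$. When $\operatorname{in}_v\varphi\in M$, write $\operatorname{in}_v\varphi=\varphi^\flat\,\bar g^{\alpha(\varphi)}$ with $\varphi^\flat\in\kappa^*$ and $\alpha(\varphi)\in\mathbf Z^r$.

If $t=1$, choose lifts $z=(1:z_1:\dots:z_\nu)$ of the coordinates of an embedding $W\subset\mathbf P^\nu$, with $z_1^\flat$ nonconstant. Let $\xi(u)\in\mathbf P^\nu$ be the center of $u$ under $z$. If $t=0$, let $\xi(u)$ be the point of $W$.

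Let $\Sigma$ be a finite set of closed points of the curve $W$; it is empty if $t=0$. We require that $\Sigma$ contain:

- the zeros and poles of the $P^\flat$ for $P\in S$, and those of the $(\sigma g_i)^\flat$;
- the critical points of $h$;
- the whole cycle of each of its periodic points.

For $\xi\in\Sigma$, let $y_\xi$ be a lift of a uniformizer at $\xi$. Define
$$a(u)=(u(g_i))_i\in\mathbf R^r,\qquad m(u)=\begin{cases}-u(y_{\xi})&\text{if }\xi=\xi(u)\in\Sigma,\\0&\text{otherwise.}\end{cases}$$
Put $\mathbf b_\xi=(-\operatorname{ord}_\xi(\sigma g_i)^\flat)_i$. Orders at the generic point are $0$.

**Proposition 5.1.** *There is an open neighborhood $U$ of $v$, stable under positive scaling, such that for $u\in U$ and $\xi=\xi(u)$:*

1. *$\xi\in W$ and $\xi(f_*u)=h(\xi)$. Moreover $u(Q_1)>0$, and $m(u)>0$ if $\xi\in\Sigma$.*
2. *$u(P)=\alpha(P)\cdot a(u)-\operatorname{ord}_\xi(P^\flat)\,m(u)$ for $P\in S$.*
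3. *$a(f_*u)=Ba(u)+m(u)\mathbf b_\xi$. If $\xi$ and $h(\xi)$ lie in $\Sigma$, then $m(f_*u)=e_\xi m(u)$.*
4. *If $\xi$ is generic and $a(u)=a(v)$, then $u|_L=v|_L$.*

*Proof.* Let $\varphi\in K$ satisfy $v(\varphi)=0$. If $t=0$, then $v(\varphi-c)<0$ for some $c\in k^*$, so $u(\varphi)=0$ for $u$ near $v$.

If $t=1$, the closure of the center of $v$ under $(z,\varphi)$ is an irreducible curve in $W\times\mathbf P^1$ dominating $W$. For each of its finitely many defining equations $G$, we have $v(G(z,\varphi))<0$. These open conditions force the center of $u$ to lie on the same curve. We obtain:

$(*)$ *For $u$ near $v$, we have $u(\varphi)=0$ unless $\xi(u)$ lies in a finite set of closed points depending on $\varphi$.*

If $\operatorname{in}_v\varphi\in\kappa$, the curve is the graph of $\varphi^\flat$. The finite set then consists of the zeros and poles of $\varphi^\flat$, and $u(\varphi)<0$ at the zeros. Together with the same argument for $(z,\sigma z)$ and the graph of $h$, this proves the first item.

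For the second and third items, let $\varphi$ be one of the functions $P$, $\sigma g_i$ or $\sigma y_{h(\xi)}$. Apply the above to $\varphi g^{-\alpha(\varphi)}$, and to its quotient by $y_\xi^{\operatorname{ord}_\xi\varphi^\flat}$ for each $\xi\in\Sigma$.

In the last item, $u(Q_i)=v(Q_i)$ by the second item. This suffices if $t=0$. If $t=1$, the Laurent monomials in $Q$ of value $0$ are the powers of a single one, say $\varphi$. The center of $u$ is the generic point of the graph of $\varphi^\flat$, so the residue of $\varphi$ is transcendental for $u$ as well. ∎

### 5.2. From convergence to recurrence

**Proposition 5.2.** *Suppose that $v_n/D_n$ converges to an eigenvaluation. Given finitely many nonzero polynomials $P$, there are integers $q,b\ge1$ such that the sequences $(v_n(P))$ eventually satisfy the recurrence with characteristic polynomial $\chi_\lambda(X)(X^q-b)$. Here $\chi_\lambda\in\mathbf Z[X]$ is the minimal polynomial of $\lambda$.*

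*Proof.* Put the given polynomials in $S$. For large $n$, the points $\xi_n=\xi(v_n)$ form an orbit of $h$.

If this orbit is infinite, or is the generic point, then $m(v_n)=0$ for large $n$, and we take $q=b=1$. Otherwise it falls into a cycle of closed points, of period $q$, which we add to $\Sigma$. Then $m(v_{n+q})=b\,m(v_n)$ for large $n$, where $b$ is the product of the $e_\xi$ along the cycle.

In both cases, $a'_n=a(v_{n+q})-b\,a(v_n)$ satisfies $a'_{n+1}=Ba'_n$ for large $n$. Since $\chi_\lambda(B)=0$, Proposition 5.1(2) concludes the proof. ∎

### 5.3. Backward orbits

**Proposition 5.3.** *Suppose that $(c_n)$ is bounded. After enlarging $\Sigma$ and shrinking $U$, the following holds. Let $(u_{-j})_{j\ge0}$ be a sequence in $U$ with $Tu_{-j-1}=u_{-j}$ and $\sup_jN(u_{-j})<\infty$. Then the points $\xi(u_{-j})$ are all generic or all exceptional.*

*Proof.* We may assume $t=1$.

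*Step 1: choice of a model.* Take $i$ so large that $z$ is a morphism on $X_i$ and the $g_j$ have their divisors on $\partial X_i$. Put $w=p_i(v)$.

For large $i$ we have $w|_L=v|_L$. Indeed $w(Q_j)=v(Q_j)$, and a nontrivial Laurent monomial in $Q$ of value $0$ is nonconstant along the center of $v$, hence along the stratum containing it. By Corollary 3.3, we may also assume that Lemma 4.1 applies to $w$ for all $n$.

The closure $\Gamma$ of the center of $v$ on $X_i$ is a curve, which $z$ maps onto $W$. Choose an affine open set $X'$ meeting $\Gamma$ such that:

- the $z_j$ are regular on $X'$;
- the boundary of $X'$ is $\{y_1\cdots y_l=0\}$, and $\{y_1=\dots=y_l=0\}$ is irreducible and contains $\Gamma\cap X'$;
- $y_1,\dots,y_l,z_1$ are part of a system of étale coordinates.

The ring $R=\mathcal O(X')[1/y_1\cdots y_l]$ contains $A$ and the $g_j^{\pm1}$. The derivation $\delta=\partial/\partial z_1$ preserves $R$ and does not increase $w$.

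Write the lift $z_1$ as $P_1/P_2$, with $P_1,P_2$ weighted homogeneous polynomials in the elements of $S$. Add to $\Sigma$ the set $z(\Gamma\setminus X')$, the critical points of $z_1^\flat$, and the zeros and poles of $P_2^\flat$. Some power of each $y_j$, divided by a monomial in $g$, has value $0$ under $v$. Add also the finite sets given by $(*)$ for these quotients, and complete the cycles.

After shrinking $U$, every $u\in U$ has its center in $\Gamma$. If moreover $\xi(u)\notin\Sigma$ and $a(u)=a(v)$, then this center lies in $X'$ and $u(y_j)=v(y_j)$ for all $j$. For such $u$ we thus have $p_i(u)=w$, and
$$u\le w\ \text{ on }R,\qquad u(P_2)=v(P_2).\tag{7}$$

*Step 2: orbits that meet $\Sigma$ infinitely often.* Put $\xi_{-j}=\xi(u_{-j})$. These points are all generic or all closed; assume the latter. If infinitely many lie in $\Sigma$, then all of them belong to one cycle contained in $\Sigma$. The numbers $m(u_{-j})$ are positive and bounded, and each backward step multiplies them by $\lambda/e_\xi\ge1$. So the cycle is exceptional.

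*Step 3: there are no other orbits.* Otherwise, after shifting the indices, no $\xi_{-j}$ lies in $\Sigma$. Then $(a(u_{-j}))$ is a bounded backward orbit of $B/\lambda$. It therefore lies in $E=\mathbf R\,a(v)$ and is constant. Since $u_0(Q_1)>0$, we can rescale so that $a(u_{-j})=a(v)$. Then (7) holds for every $u_{-j}$.

Put $P=P_1-z_1^\flat(\xi_0)P_2$. We have $u_0(P)<v(P)$, and $P^\flat$ has a simple zero at $\xi_0$. Consider
$$\psi=\sigma^jP\cdot g^{-\alpha(\sigma^jP)}\in R .$$
By Lemma 4.1, $w(\psi)=0$, and the residue of $\psi$ for $w$ is $(\sigma^jP)^\flat\in\kappa$. This function has a simple zero at $\xi_{-j}$, because the orbit avoids $\Sigma$.

The derivation induced by $\delta$ on the residue field restricts to $d/dz_1^\flat$ on $\kappa$. So the residue of $\delta\psi$ is a unit at $\xi_{-j}$. Write it as $G(z^\flat)/G'(z^\flat)$, with polynomials $G,G'$ that do not vanish at $\xi_{-j}$.

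The element $G'(z)\delta\psi-G(z)$ of $R$ has negative value under $w$, hence under $u_{-j}$ by (7). It follows that $u_{-j}(\delta\psi)=0$. Now $\delta$ is a fixed $K$-linear combination of the $\partial_i$, and the $N(u_{-j})$ are bounded. Therefore $u_{-j}(\psi)\ge-C$, with $C$ independent of $j$. On the other hand,
$$u_{-j}(\psi)=\lambda^j\big(u_0(P)-v(P)\big)\longrightarrow-\infty .$$
This is a contradiction. ∎

## 6. Dynamics when $(c_n)$ is unbounded

In this section $(c_n)$ is unbounded, and we prove case (2) of Theorem B. By Theorem 2.3, $\lambda_2=\lambda^2$. Write $\langle\alpha,\beta\rangle=\alpha\cdot\beta\cdot H^{d-2}$.

**Lemma 6.1.** *There are $\theta<1$ and $C>0$ with the following property. Let $\alpha\le aH$ be nef, let $\beta,\gamma\in\{H,H_1\}$, and put $R_m=\langle\alpha_m,\gamma_m\rangle/\langle\beta_m,\gamma_m\rangle$. Then*
$$|\sqrt{R_{m+1}}-\sqrt{R_m}|\le C\sqrt a\,\theta^m.$$

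*Proof.* For $0\le j\le d-2$, put
$$r_j=\frac{\alpha_{m+1}\cdot\gamma_{m+1}\cdot H_1^j\cdot H^{d-2-j}}{\beta_{m+1}\cdot\gamma_{m+1}\cdot H_1^j\cdot H^{d-2-j}} .$$
Then $r_0=R_{m+1}$, and $r_{d-2}=R_m$ by the projection formula.

Apply Lemma 2.2 to $\alpha_{m+1},H,\beta_{m+1},H_1$, with the fixed factor $\gamma_{m+1}\cdot H_1^j\cdot H^{d-3-j}$. Since $H$ and $H_1$ are comparable, we get
$$|\sqrt{r_j}-\sqrt{r_{j+1}}|\le C\,\frac{\sqrt{a\,\deg_3(f^{m+1})\,D_{m+1}}}{\deg_2(f^{m+1})} .$$
Any $\theta$ with $\sqrt{\lambda_1\lambda_3}/\lambda_2<\theta<1$ works. ∎

Apply the lemma to $(\alpha,\beta,\gamma)=(H_1,H,H)$ and to $(H_1,H,H_1)$, and multiply the two ratios. This shows that $\deg_2(f^{m+1})/\deg_2(f^m)$ converges, necessarily to $\lambda^2$; see also [Hu26]. For nonconstant $P\in A$, the lemma also gives limits
$$G_j=\lim_m\frac{\langle H_{m+j},H_m\rangle}{\deg_2(f^m)},\qquad G_j(P)=\lim_m\frac{\langle\alpha^P_{m+j},H_m\rangle}{\deg_2(f^m)} .$$

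Call $n$ an *$\varepsilon$-record* if $c_n\ge\varepsilon\max_{i\le n}c_i$, and a *record* if this holds with $\varepsilon=1$. There are infinitely many records. The ratios $c_{n+1}/c_n$ lie between two positive constants. So the neighbors of an $\varepsilon$-record are $\varepsilon'$-records, for some $\varepsilon'>0$ depending only on $\varepsilon$ and $f$.

**Lemma 6.2.** *There is an eigenvaluation $v$ such that, for every $\varepsilon\in(0,1]$, $v_n/D_n\to v$ along the $\varepsilon$-records.*

*Proof.* We first show that $G_j/\lambda^j$ is unbounded. Lemma 2.2, with two classes equal to $H_m$, gives
$$\langle H_m,H_m\rangle D_{m+j}\le4\langle H_{m+j},H_m\rangle D_m .$$
If $m+j$ is a record, then $D_{m+j}\ge\lambda^mD_j$. Lemma 6.1 with $\alpha=H_j$ and $a=D_j$ then yields
$$\sqrt{G_j}\ge\sqrt{D_j}\,\Big(\frac1{2\sqrt{c_m}}-C\theta^m\Big).$$
Fix $m$ such that the last factor is positive, and let $m+j$ run through the records. Since $c_j\ge c_{m+j}/c_m\to\infty$, the claim follows.

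Next apply Lemma 2.2 to $\alpha_n^P,H,H_n,H_{n-j}$. Since $\langle\alpha^P_n,H\rangle=v_n(P)$, we get
$$\left|\sqrt{\frac{v_n(P)}{D_n}}-\sqrt{\frac{\langle\alpha_n^P,H_{n-j}\rangle}{\langle H_n,H_{n-j}\rangle}}\right|^2\le\frac{\deg P\cdot\deg_2(f^n)\,D_{n-j}}{D_n\,\langle H_n,H_{n-j}\rangle}.$$
Fix $j$ with $G_j>0$, and let $n\to\infty$ along the $\varepsilon$-records. The second square root tends to $\sqrt{G_j(P)/G_j}$. The right side has upper limit at most $\deg P\cdot\lambda^j/(\varepsilon G_j)$, which is arbitrarily small for suitable $j$. So $v_n(P)/D_n$ converges along the $\varepsilon$-records. The limit $v(P)$ does not depend on $\varepsilon$, and it defines a degree function with $\|v\|=1$.

At a record, $D_0+\dots+D_n\le CD_n$, so $v\in\mathcal V$ by (3). Comparing a record with its two neighbors gives $f_*v=\mu v$, where $\mu=\lim D_n/D_{n-1}\ge\lambda$, the limit being taken along records. Finally $\mu^j=\|f_*^jv\|\le D_j$ for all $j$, so $\mu=\lambda$. ∎

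**Proposition 6.3.** *Case (2) of Theorem B holds.*

*Proof.* Use the coordinates of §5.1 at $v$. Choose a linear form $\ell$ with $\ell\circ B=\lambda\ell$ and $\ell(a(v))=1$. Put
$$\ell_n=\ell(a(v_n))/\lambda^n,\qquad \mu_n=m(v_n)/\lambda^n,\qquad \xi_n=\xi(v_n),\qquad\varepsilon=\frac1{10c_1}.$$

Let $I$ be an interval of $\varepsilon$-records with first element $n_0$. If $I$ is finite, let $I^+$ be obtained by adding the next integer; otherwise put $I^+=I$. The estimates below hold as $n_0\to\infty$, uniformly on $I^+$. By Lemma 6.2, we have $v_n\in U$, $\ell_n=(1+o(1))c_n$ and $\mu_n=o(\ell_n)$. By Proposition 5.1,
$$\ell_{n+1}=\ell_n+\lambda^{-1}\ell(\mathbf b_{\xi_n})\,\mu_n .$$

The orbit $(\xi_n)$ visits each nonperiodic point of $\Sigma$ at most once. If it enters a nonexceptional cycle of $\Sigma$, then $\mu_n$ decays geometrically from that time on. If it enters an exceptional cycle at a time $n_1$, then $\mu_n$ is constant from that time on. In all cases
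$$\ell_n=(1+o(1))\,\ell_{n_0}+b\max(n-n_1,0)\qquad(n\in I^+),\tag{8}$$
where $b$ depends on $I$, and $b=0$ unless an exceptional cycle is reached.

Suppose that every maximal interval of $\varepsilon$-records is finite. Choose one, $I$, that contains a record $n$ and starts very late. Since $n_0-1$ is not an $\varepsilon$-record, $c_{n_0}\le c_1c_{n_0-1}<c_n/10$. Hence $b>0$ in (8). But then (8) shows that the last element of $I^+$ is an $\varepsilon$-record, which contradicts maximality.

So all large $n$ are $\varepsilon$-records, and $v_n/D_n\to v$. Apply (8) to an interval $[n_0,\infty)$. Since $(c_n)$ is unbounded, $b>0$ and $c_n\sim\ell_n\sim bn$. An exceptional cycle exists, so $\lambda$ is an integer. ∎

## 7. Dynamics when $(c_n)$ is bounded

In this section $(c_n)$ is bounded, and we prove case (1) of Theorem B. By (3), every $T$-orbit in $\mathcal V$ stays in a compact set $\{N\le C\}$.

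### 7.1. The tree of recurrent valuations

Fix an idempotent ultrafilter $\omega$ on the positive integers; see [HS98]. It is nonprincipal, and it contains the set of multiples of each $q\ge1$. Define
$$\pi:\mathcal V\to\mathcal V,\qquad\pi u=\lim_{n\to\omega}T^nu .$$
This map is homogeneous and order preserving. Since $T$ is continuous, $\pi T=T\pi$ and $\pi^2=\pi$.

By Lemma 3.4 with $p=1$, the functions $w\mapsto T^nw(P)$ are uniformly Lipschitz on each $\Delta_i$. So $\pi$ is continuous on $\Delta_i$, and the convergence along $\omega$ is uniform on its compact subsets.

Set
$$\mathcal P=\{u\in\mathcal V:\pi u=u,\ \|u\|=1\}.$$
If $w\in\mathcal V$ and $w\ge u$ for some $u\in\mathcal P$, then $\pi w\ge u$. In that case $[\pi w]:=\pi w/\|\pi w\|$ belongs to $\mathcal P$. The map $T$ induces a continuous injection $\tau:\mathcal P\to\mathcal P$, and $\tau^nu\to u$ along $\omega$ for every $u\in\mathcal P$.

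**Lemma 7.1.** *The space $\mathcal P$ is path connected and locally path connected.*

*Proof.* Let $u\in\mathcal P$ and $\varepsilon>0$. By Corollary 3.3, $p_j(u)\le u+\varepsilon\deg$ for large $j$. By (4),
$$\pi p_j(u)\ \text{ decreases to }\ u.\tag{9}$$

Concatenate, for $j\ge i$, the trajectories of §3.3 that join $p_j(u)$ to $p_{j+1}(u)$, and add the endpoint $u$. Call this path $\rho_{u,i}$. Each of its points $w$ satisfies
$$u\le w\le p_i(u),\qquad p_i(w)=p_i(u),\tag{10}$$
and the center of $w$ on $X_i$ specializes to that of $u$. By (9) and the continuity of $\pi$ on skeleta, $[\pi\rho_{u,i}]$ is a continuous path in $\mathcal P$ from $[\pi p_i(u)]$ to $u$.

For $i=0$ all these paths start at $[\pi\deg]$. So $\mathcal P$ is path connected.

Now fix $v\in\mathcal P$, and choose $i$ with $\pi p_i(v)$ close to $v$. If $u\in\mathcal P$ is close enough to $v$, then $p_i(u)$ and $p_i(v)$ are joined by a short path in $\Delta_i$. Its image under $[\pi]$, together with $[\pi\rho_{u,i}]$ and $[\pi\rho_{v,i}]$, joins $u$ to $v$. By (10), the resulting path stays close to $v$. ∎

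**Lemma 7.2.** *The space $\mathcal P$ contains no simple closed curve.*

*Proof.* Let $J$ be such a curve. The functions $u(P)/(\sum_iu(x_i)^2)^{1/2}$ separate its points. By the Stone–Weierstrass theorem, a homeomorphism from $J$ to the unit circle is uniformly approximated by a complex polynomial $\Phi$ in finitely many of them.

We view $\Phi$ as a smooth function of a vector $V=(u(P))_{P\in S}$, where $S$ is a finite set containing the coordinates. It is homogeneous of degree $0$, and it is defined where the $u(x_i)$ are not all zero. The loop $\Phi|_J$ winds once around $0$.

By (9) and Dini's theorem, the loop $\Phi\circ\pi\circ p_i|_J$ also winds once around $0$ for large $i$. Fix such an $i$. The retractions of §3.3 contract the loop $p_i|_J$ to the point $\deg$ inside $\Delta_i$. They increase degree functions, so the resulting disc $\phi:\mathbb D\to\Delta_i$ satisfies $\|\pi\phi\|>0$. We replace $\phi$ by a close piecewise linear approximation.

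Along $\omega$, the maps $\Phi\circ T^n\circ\phi$ converge uniformly to $\Phi\circ\pi\circ\phi$. By the winding number, for infinitely many $n$ their images contain a fixed disc around $0$.

We now bound their area. Since $\Phi$ is homogeneous of degree $0$, the form $d\Phi\wedge d\bar\Phi$ is the contraction of the $3$-form $d\log|V|\wedge d\Phi\wedge d\bar\Phi$ with the Euler vector field. Near almost every point of $\mathbb D$, we have $V=\lambda^{-n}\mathsf M\phi$, where $\mathsf M$ is one of the linear pieces of Lemma 3.4. The Jacobian is therefore a trilinear alternating expression, with bounded coefficients, in the vectors
$$\lambda^{-n}\mathsf M\phi,\qquad \lambda^{-n}\mathsf M\,\partial_1\phi,\qquad \lambda^{-n}\mathsf M\,\partial_2\phi.$$
By Lemma 3.4 it is $O(\lambda^{-3n}\deg_3f^n)$. Since $\lambda_3<\lambda^3$, the area of the image tends to $0$ along $\omega$. This is a contradiction. ∎

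Thus any two points $x,y\in\mathcal P$ are joined by a unique arc $[x,y]$, and $\tau[x,y]=[\tau x,\tau y]$. The components of $\mathcal P\setminus\{v\}$ are open. Two points $x,y$ lie in the same component exactly when $v\notin[x,y]$. We call $v$ a *branch point* if there are at least three components.

### 7.2. There are no branch points

**Lemma 7.3.** *Let $v$ be a branch point. Then some iterate $T^q$ fixes pointwise three arcs that start at $v$ and enter distinct components of $\mathcal P\setminus\{v\}$.*

*Proof.* Pick $u_1,u_2,u_3$ in distinct components. Choose $q\ge1$ such that each $\tau^qu_i$ lies in the component of $u_i$. The point $v$ is the only common point of the three arcs $[u_i,u_j]$, and also of their images. So $\tau^qv=v$.

The intersection $[v,u_i]\cap[v,\tau^qu_i]$ is a nondegenerate arc. For $x\in[v,u_i]$ near $v$, it contains both $x$ and $y=\tau^qx$. Suppose that $y\neq x$.

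If $y\in[v,x]$, then all the $\tau^{qj}x$ with $j\ge1$ lie in $[v,y]$. If $x\in[v,y]$, then $y\in[v,\tau^{qj}x]$ for all $j\ge1$, so none of these points lies in the component of $x$ in $\mathcal P\setminus\{y\}$. Both cases contradict the convergence $\tau^nx\to x$ along $\omega$.

Hence $T^qx=cx$ for some $c>0$, and $\pi x=x$ forces $c=1$. ∎

**Proposition 7.4.** *The space $\mathcal P$ has no branch point, and $T^2u=u$ for all $u\in\mathcal P$.*

*Proof.* Suppose that $v$ is a branch point. Replace $f$ by the iterate of Lemma 7.3, keeping the same map $\pi$. The point $\pi w$ is still a limit point of the orbit of $w$. Now $v$ and all points of the three arcs are eigenvaluations. We call the three arcs with $v$ removed the *legs*, and we shorten them whenever needed.

*Step 1: for large $i$, every point $u$ of a leg lies in the same component of $\mathcal P\setminus\{v\}$ as $[\pi p_i(u)]$.*

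Take $U$ as in Propositions 5.1 and 5.3. Take $\varepsilon$ small and $\mathcal B$ as in Corollary 3.3. Choose $i$ such that the $g_j$, the $y_\xi$ and the elements of $\mathcal B$ have their divisors on $\partial X_i$. If $t=1$, require also that $z$ be a morphism on $X_i$.

Let $u$ be a point of a leg close to $v$, and let $w$ be a point of $\rho_{u,i}$. Then $w=u$ on $\mathcal B$, so
$$u\le T^nw\le v+C\varepsilon\deg\qquad\text{for all }n\ge0 .$$
Hence the whole orbit of $w$ lies in $U$. Moreover $a(w)=a(u)$, $w(y_\xi)=u(y_\xi)$ for $\xi\in\Sigma$, and $\xi(w)$ specializes to $\xi(u)$.

It suffices to prove that $\pi w$ is not proportional to $v$. Proposition 5.3, applied to the constant sequence $u$, leaves two cases.

If $\xi=\xi(u)$ is exceptional, then $w(y_\xi)<0$, so $\xi(w)=\xi$. This point is fixed by $h$, and Proposition 5.1(3) gives $T^nw(y_\xi)=u(y_\xi)$ for all $n$. Thus $\pi w(y_\xi)<0$, whereas $v(y_\xi)=0$.

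If $\xi(u)$ is generic, so is $\xi(w)$, and $a(T^nw)=(B/\lambda)^na(u)=a(u)$. Suppose that $\pi w=cv$. Then $a(u)=c\,a(v)$ and $u\le cv$. Proposition 5.1(4) and Lemma 3.1 give $u=cv$, which is false.

*Step 2: one leg is collapsed by $p_i$.*

Let $S'$ be a finite set of polynomials that contains the coordinates and whose values determine $p_i$. By Step 1, the images of the three legs in $\mathbf R^{S'}$ are pairwise disjoint.

Apply §§4–5 again at $v$, now with a set containing $S'$. Let $u$ be a point of a leg close to $v$. In the new coordinates, one of the following holds.

- The point $\xi(u)$ is generic and $a(u)\in\ker(B-\lambda)$. This kernel has dimension at most $2$, and dimension $1$ if $t=1$.
- We have $t=1$, the point $\xi=\xi(u)$ is one of at most two exceptional points, and $(\lambda-B)a(u)=m(u)\mathbf b_\xi$ with $m(u)>0$.

By Proposition 5.1(2), the vectors $u|_{S'}$ lie in the union of two half-planes bounded by the line $\mathbf R\,v|_{S'}$. With the normalization $\|u\|=1$, and near $v|_{S'}$, they therefore lie in a topological interval through $v|_{S'}$.

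The images of the legs are three disjoint connected subsets of this interval, and each has $v|_{S'}$ in its closure. So one of them is the single point $v|_{S'}$.

*Step 3: conclusion.*

On that leg, $p_i(u)=p_i(v)$. By Step 1, $[\pi p_i(v)]$ lies in the component of that leg. This component is open and $\pi p_i$ is continuous. So it also contains $[\pi p_i(u')]$ for the points $u'$ of the other legs that are close to $v$. This contradicts Step 1. Hence there is no branch point.

We return to the original $f$. Every finite subset of $\mathcal P$ now lies on an arc. So $\mathcal P$ carries a total order compatible with its arcs, and the open half-lines for this order are open sets. The injection $\tau$ is monotone, so $\tau^2$ is increasing. If $\tau^2u>u$, then $\tau^{2j}u\ge\tau^2u$ for all $j\ge1$, which contradicts recurrence. The case $\tau^2u<u$ is symmetric. Hence $\tau^2u=u$, and $T^2u=u$ as before. ∎

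### 7.3. Convergence

**Proposition 7.5.** *Case (1) of Theorem B holds, with $v=\pi\deg$.*

*Proof.* We have $\|v\|\ge1$, and $T^2v=v$ by Proposition 7.4. Replace $f$ by $f^2$. Then $v$ is an eigenvaluation, and it belongs to the set $\Omega$ of limit points of $(T^n\deg)$. We must show that $\Omega=\{v\}$.

Let $u\in\Omega$ and $\varepsilon>0$. By Corollary 3.3 and (4), there is $n$ such that
$$T^{n+j}\deg\le T^ju+\varepsilon\deg\qquad\text{for all }j\ge0 .$$
Taking $u=v$ shows that every point of $\Omega$ is at most $v$. For an arbitrary $u\in\Omega$, choose $j$ such that $T^{n+j}\deg$ is close to $v$. Since $T^ju\le v$, the point $T^ju$ is then close to $v$ as well. Thus every nonempty closed $T$-invariant subset of $\Omega$ contains $v$.

Suppose that $\Omega\ne\{v\}$. Take $U$ as in Proposition 5.3, and a closed neighborhood $U'\subset U$ of $v$ that does not contain $\Omega$. The orbit of $\deg$ comes arbitrarily close to $v$, and each time it later leaves $U'$. The lengths of these stays in $U'$ tend to infinity.

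Passing to the limit at the last time of each stay, we obtain a backward orbit $(u_{-j})_{j\ge0}$ in $\Omega\cap U'$. The point $Tu_0$ is not interior to $U'$, so $u_0\ne v$. The set of limit points of $(u_{-j})$ is nonempty, closed and invariant, so it contains $v$.

If the $\xi(u_{-j})$ were exceptional, then $m(u_{-j})$ would be a positive constant. This is impossible, since $v(y_\xi)=0$ for all $\xi\in\Sigma$. By Proposition 5.3, they are therefore generic.

The bounded backward orbit $(a(u_{-j}))$ of $B/\lambda$ lies in $E$, so it is $2$-periodic. It accumulates at the fixed vector $a(v)$, hence $a(u_0)=a(v)$. Since $u_0\le v$, Proposition 5.1(4) and Lemma 3.1 give $u_0=v$. This is a contradiction. ∎

Propositions 6.3 and 7.5 prove Theorem B.

## 8. Proof of Theorem A and the automorphism case

In both cases of Theorem B, $v_{2n}/D_{2n}$ converges to an eigenvaluation of $f^2$. Apply Proposition 5.2 to $f^2$ and to the two polynomials $P$ and $\sigma P$. The even terms and the odd terms of $(\deg(P\circ f^n))$ then eventually satisfy one recurrence, with characteristic polynomial $\chi(X)(X^q-b)$. So the whole sequence eventually satisfies the recurrence with characteristic polynomial $\chi(X^2)(X^{2q}-b)$.

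For $\deg f^n$, adjoin indeterminates $t_1,\dots,t_d$ to the ground field and take $P=\sum t_ix_i$. Then $\deg(P\circ f^n)=\deg f^n$ for all $n$. This proves Theorem A.

An automorphism of $\mathbf A^3$ has $\lambda_3=1$, so it satisfies (H) as soon as $\lambda_1>1$. This proves the first assertion of Theorem C. The same argument applies to birational polynomial endomorphisms of $\mathbf A^3$.

## 9. Examples

We prove the second assertion of Theorem C. The mechanism, an irrational rotation inside a maximum, is that of [HP07]. Consider the automorphisms
$$f=(x_2,\ x_3,\ x_4,\ x_1+x_2^4x_4),\qquad \phi=(x_1,\ x_2,\ x_3,\ x_4+x_3^2),$$
and put $g=\phi\circ f\circ\phi^{-1}$.

Define $(X_1,\dots,X_4)=\phi^{-1}$ and $X_{n+1}=X_{n-3}+X_{n-2}^4X_n$. Then
$$g^n=(X_{n+1},\ X_{n+2},\ X_{n+3},\ X_{n+4}+X_{n+3}^2).$$
The degrees $a_n=\deg X_n$ start with $1,1,1,2$, and $a_{n+1}=a_n+4a_{n-2}$ for $n\ge4$. The characteristic polynomial of this recurrence is $(X-2)(X^2+X+2)$.

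Put $b_n=a_n-2a_{n-1}$. We have $b_4=0$, $b_5=2$ and $b_{n+1}=-b_n-2b_{n-1}$. Thus $b_n\equiv2\pmod4$ for $n\ge5$, and in particular $b_n\ne0$. Therefore
$$\deg g^n=2a_{n+3}+\max(b_{n+4},0)\qquad(n\ge1),$$
and $\lambda_1(g)=2$.

With $\zeta=(-1+i\sqrt7)/2$, we have $b_{n+4}=2(\zeta^n-\bar\zeta^n)/(\zeta-\bar\zeta)$. The number $\zeta/\bar\zeta$ has trace $-3/2$, so it is not a root of unity. Hence $(b_n)$ takes both signs on every infinite arithmetic progression.

The zero set of $\max(b_n,0)$ is thus infinite and contains no infinite arithmetic progression. By the Skolem–Mahler–Lech theorem, this sequence satisfies no linear recurrence, and so neither does $(\deg g^n)$. For $d>4$, take the product of $g$ with the identity. This completes the proof of Theorem C.

Deleting the variable $x_1$ gives an endomorphism of $\mathbf A^3$ with the same degree sequence. It is conjugate to the monomial map $(x_2,x_3,x_4)\mapsto(x_3,x_4,x_2^4x_4)$, for which $\lambda_1=2$ and $\lambda_3=4$. So Theorem A fails without (H).
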